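\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notations}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\real}{\mathbb{R}}
\newcommand{\comp}{\mathbb{C}}
\newcommand{\inte}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pd}{\partial}
\newcommand{\pdb}{\bar{\partial}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hp}{\hslash}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
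\newcommand{\sD}{\mathscr{D}}

\begin{document}

\title[Scattering diagrams and Tian--Todorov solutions]{Scattering diagrams as semi-classical limits\\ of Tian--Todorov solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Maurer--Cartan solutions on a semi-flat Calabi--Yau manifold which are polarized and lie in Kuranishi's gauge $\pdb^*\Phi=0$. If their gauges stay bounded in the large complex structure limit, they subconverge to Lipschitz solutions of a Monge--Amp\`ere equation, whose piecewise affine solutions are exactly the consistent scattering diagrams. Conversely, every normalized consistent scattering diagram, in any dimension, is such a limit. Thus the tropical shape of the walls, which is a hypothesis in a theorem of Chan, Leung and Ma, follows from the equations, and their theorem has a converse. When the exponents lie in a strictly convex cone, we construct the solution from the incoming walls alone, and it computes all wall crossing factors up to exponentially small errors.
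\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

In the Strominger--Yau--Zaslow picture \cite{SYZ}, a mirror Calabi--Yau manifold is obtained by correcting the semi-flat complex structure of a torus bundle over an affine manifold. There are two descriptions of the corrections. Fukaya \cite{Fuk}, guided by Witten's deformation of Hodge theory, proposed to use solutions of the Maurer--Cartan (MC) equation
\begin{equation}\label{MC}
\pdb\Phi+\tfrac12[\Phi,\Phi]=0
\end{equation}
whose Fourier modes concentrate on walls as a parameter $\hp$ tends to $0$. Kontsevich--Soibelman \cite{KS} and Gross--Siebert \cite{GS} work with the walls directly, organized into consistent scattering diagrams.

Chan, Leung and Ma \cite{CLM} related the two descriptions by two theorems. The first says that a MC solution determines a consistent scattering diagram under two assumptions. Assumption I asks that the solution concentrate at scale $\hp^{1/2}$ on given tropical half-hyperplanes around one joint, with exponents tangent to them and leading vector fields normal to them. Assumption II asks that its integrals across the walls converge. The second theorem constructs such a solution from two transversal walls, modulo exponentially small terms, and recovers the wall crossing factors up to $O(\hp^{1/2})$.

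The method was extended to finite collections of initial walls and other graded Lie algebras by Leung--Ma--Young \cite{LMY}, to Landau--Ginzburg models by Chan--Ma \cite{CM}, and to holomorphic pairs by Fantini \cite{Fan}. A global version for toric degenerations was proved in \cite{CLM2}. In all these works the forms belong to a class which is concentrated on polyhedra by definition, and in the local constructions the gauge is fixed by integrating along straight lines. Tropical geometry is therefore part of the input. The gauge provided by Hodge theory is instead $\pdb^*\Phi=0$. For products on the Witten complex, the semi-classical analysis in the Hodge gauge was done in \cite{KLC}. We know of no such analysis for scattering.

In this paper we show that the Hodge theoretic conditions produce the tropical geometry, and that they produce all normalized consistent scattering diagrams.

\subsection{Main results}

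We work over a bounded convex open set $U$ of the Legendre dual base, in any dimension $n\ge2$ and with any Hessian metric $g$. Let $x$ be the affine coordinates, $w=\log z$ the holomorphic coordinates, $\omega$ the K\"ahler form, and $\ep=\hp/4\pi$. A MC solution over $\comp[[t]]$ is trivialized by a \emph{gauge}, which is a formal change of variables $w\mapsto w+u(x,w)$. As in \cite{CLM}, wall crossing factors are read off from the limit of the gauge, called the \emph{semi-classical limit}.

We call a solution of \eqref{MC} a \emph{Tian--Todorov solution} if
\[
\Phi\lrcorner\,\omega=0,\qquad \pdb^*\Phi=0 .
\]
These conditions are satisfied by the canonical polarized deformations of a compact Calabi--Yau manifold \cite{Tian,Tod}. A family of MC solutions is \emph{admissible} if $u$ and $\hp\Phi$ are locally bounded and a weak form of the two conditions holds as $\hp\to0$. It has \emph{finitely many chambers} if, at each order in $t$, it tends to zero on a dense open set with finitely many components. No regularity of the complement is required. See Definition \ref{def:adm}.

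Our starting point is that the gauge of a Tian--Todorov solution is a gradient $u=\nabla h$, where, up to a factor independent of $x$,
\begin{equation}\label{MAe}
\det(I+D\nabla h)=\det(I-\ep g\nabla^2h).
\end{equation}
Here $\nabla$ differentiates in $x$ and $D$ in $w$. This is a viscous regularization of
\begin{equation}\label{MA0}
\det(I+D\nabla h)=1 .
\end{equation}
We show in Proposition \ref{prop:dict} that \emph{consistent scattering diagrams are the same as piecewise affine solutions of \eqref{MA0}}. The walls lie along the kinks of $h$.

\begin{theorem}[see Theorem \ref{thm:limits}]\label{intro1}
Every admissible family has a semi-classical limit along a subsequence. The limits which occur are exactly the gradients of the locally Lipschitz solutions of \eqref{MA0}. If the family has finitely many chambers, the limit is a consistent scattering diagram. Families of Tian--Todorov solutions with locally bounded gauges are admissible, and their diagrams are normalized, that is, the logarithms of the wall crossing factors have no constant terms.
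\end{theorem}

Assumption I implies admissibility and finiteness of the chambers (Proposition \ref{prop:compare}), so this contains the first theorem of \cite{CLM}. Assumption II only serves to avoid the subsequence. It is now a conclusion that the walls are polyhedral, that the exponents are tangent to them, and that the vector fields are normal to them. The converse holds as well.

\begin{theorem}[see Theorem \ref{thm:converse}]\label{intro2}
Every normalized consistent scattering diagram in a convex neighborhood of $\overline U$ is the semi-classical limit on $U$ of a family of Tian--Todorov solutions with bounded gauges and finitely many chambers. The Fourier modes of these solutions converge weakly as measures to $-\sum_P\delta_P\,\mathrm{Log}(\Theta_P)$, the sum being over the walls.
\end{theorem}

When the exponents lie in a strictly convex cone, as in the second theorem of \cite{CLM} and in \cite{LMY}, the diagram need not be known in advance. It is enough to prescribe its trace on a hyperplane through which the walls enter.

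\begin{theorem}[see Theorem \ref{thm:cauchy} and Proposition \ref{prop:conv}]\label{intro3}
Mollify any piecewise affine incoming data at scale $\hp^{1/2}$ and solve the Dirichlet problem for \eqref{MAe}. The resulting Tian--Todorov solutions converge as measures to the unique consistent scattering diagram with these incoming data. Each Fourier coefficient is $O(e^{-c/\hp})$ away from finitely many hyperplanes, and there the gauge equals the path ordered product up to $O(e^{-c/\hp})$. For convergent data, in the region where the monomials have modulus less than $1$, the series converge and define K\"ahler manifolds with holomorphic volume forms.
\end{theorem}

No genericity is needed. For two walls this gives the Kontsevich--Soibelman completion (Example \ref{ex:two}), now from an exact solution in the Hodge gauge.

For $n=2$, equation \eqref{MA0} is Pleba\'nski's first heavenly equation \cite{Ple} for the function $(x,w)+h$. Solutions of heavenly equations have been attached to wall crossing data through Riemann--Hilbert problems by Bridgeland--Strachan \cite{BS} and Alexandrov--Pioline \cite{AP}. Those solutions are holomorphic, whereas ours are weak solutions singular along the walls.

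Like those of \cite{CLM}, our results are local on the smooth part of the base. Two further limitations are recorded in Remark \ref{rem:open}.

\subsection{A reader's guide}

Section \ref{sec:TT} derives \eqref{MAe}, and Section \ref{sec:diag} identifies scattering diagrams with solutions of \eqref{MA0}. Section \ref{sec:limits} proves Theorem \ref{intro1}. The point is that both sides of \eqref{MAe} are sums of Jacobian minors, which pass to weak limits. Section \ref{sec:analysis} contains the asymptotic analysis of the Witten Laplacian near intersecting walls. Its key results are Lemmas \ref{lem:linear} and \ref{lem:cancel}. Theorems \ref{intro3} and \ref{intro2} are deduced in Section \ref{sec:exist}.

\section{Tian--Todorov solutions in the semi-flat case}\label{sec:TT}

\subsection{The semi-flat manifold and its Fourier modes}

Let $M=\inte^n$, let $N$ be the dual lattice with pairing $(\cdot,\cdot)$, and let $U\subset M_\real$ be bounded, convex and open. Let $\phi$ be a smooth function on $M_\real$ with positive definite Hessian; a potential given near $\overline U$ can always be so extended. Put $g=(\nabla^2\phi)^{-1}$. On $\check X=U\times N_\real/2\pi N$, with coordinates $(x,\theta)$, set
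\[
w=\frac{\nabla\phi(x)}{2\ep}+i\theta,\quad z^m=e^{(m,w)},\quad \Omega=dw_1\wedge\dots\wedge dw_n,
\]
\[
\omega=\sum dx_k\wedge d\theta_k=i\ep\sum g_{jk}\,dw_j\wedge d\bar w_k .
\]
Up to constants this is the setting of \cite[\S2]{CLM}, with the $B$-field absorbed into $\theta$.

Let $\pd_k,D_k$ be the complex vector fields dual to the coframe $dx_k,dw_k$. Thus $\pd_k(f(x)z^m)=(\pd f/\pd x_k)z^m$ and $D_k(f(x)z^m)=m_kfz^m$. We write $\pd_m=\sum m_k\pd_k$ and $D_\nu=\sum\nu_kD_k$. The $\pd_k$ span $T^{0,1}\check X$. Since $\bar w=\ep^{-1}\nabla\phi-w$, the holomorphic coordinate fields are
\begin{equation}\label{check}
\check\pd_j=D_j+\ep\sum_kg_{jk}\pd_k .
\end{equation}

\begin{notation}
A \emph{series} is an expression $f=\sum_{j\ge0}\sum_m f_{m,j}(x)z^mt^j$ with finitely many \emph{modes} $m\in M$ for each $j$. In a family depending on $\ep$, these finite sets are independent of $\ep$. Regularity, bounds and limits are understood coefficient by coefficient. The zero mode of $f$ is $\langle f\rangle=\sum_jf_{0,j}t^j$. For a vector $u$ of series we put $(\nabla u)_{jk}=\pd_ku_j$ and $(Du)_{jk}=D_ku_j$. Series denoted by $u$, $h$ or $\Phi$ are always divisible by $t$.
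\end{notation}

We write $G=\id+u$ for the formal map $(x,w)\mapsto(x,w+u)$, so that $z^m\circ G=z^me^{(m,u)}$. These maps form a group, whose operations are polynomial in the coefficients. We have
\begin{equation}\label{CT}
\langle (f\circ G)\det(I+Du)\rangle=\langle f\rangle .
\end{equation}
Indeed, for fixed $x$ the zero mode is the normalized integral of the closed form $f\Omega$ over the compact torus. By Cartan's formula it is unchanged under the isotopy $\id+su$, $0\le s\le 1$.

\subsection{Gauges}

We identify $\Phi=\sum\Phi_{jk}\,\pdb x_k\otimes\check\pd_j$ with the matrix of smooth series $(\Phi_{jk})$, as in the Fourier transform of \cite{CLM}. Define
\begin{equation}\label{cayley}
A=\Phi(I+\ep g\Phi)^{-1},\qquad\text{so that}\qquad \Phi=A(I-\ep gA)^{-1}.
\end{equation}
A direct computation gives
\begin{equation}\label{skew}
A-A^T=(I+\ep\Phi^Tg)^{-1}(\Phi-\Phi^T)(I+\ep g\Phi)^{-1}.
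\end{equation}
The substitution \eqref{cayley} removes $\ep$ from the MC equation.

\begin{lemma}\label{lem:gauge}
$\Phi$ solves \eqref{MC} if and only if the fields $Y_k=\pd_k+\sum_jA_{jk}D_j$ commute, and this holds if and only if there is $G=\id+u$ with
\begin{equation}\label{gauge}
\nabla u=A\circ G .
\end{equation}
Such a $G$, called a \emph{gauge} of $\Phi$, is unique up to $G\mapsto G\circ\sigma$ with $\sigma$ independent of $x$.
\end{lemma}

\begin{proof}
Equation \eqref{MC} says that the fields $\pd_k+\sum_j\Phi_{jk}\check\pd_j$ span an involutive distribution. By \eqref{check} the $Y_k$ span the same distribution. Their brackets have no $\pd$-components, so involutivity means that they commute.

Equation \eqref{gauge} is equivalent to $\pd_k(f\circ G)=(Y_kf)\circ G$ for all $f$. This implies that the $Y_k$ commute, and that $G^{-1}\circ G'$ is independent of $x$ for any two gauges. Conversely, suppose that the $Y_k$ commute and that \eqref{gauge} holds modulo $t^j$. Since $t$ divides $A$,
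\[
\pd_k(A_{il}\circ G)-\pd_l(A_{ik}\circ G)\equiv(Y_kA_{il}-Y_lA_{ik})\circ G=0\pmod{t^{j+1}} .
\]
The Poincar\'e lemma then gives the next coefficient of $u$.
\end{proof}

In particular every smooth $u$ defines a MC solution. The functions $W=w\circ G^{-1}$ are holomorphic coordinates for it. If $\Phi=e^\varphi*0$ as in \cite{CLM}, one can take $z^m\circ G^{-1}=e^\varphi(z^m)$. Applying $D$ to \eqref{gauge} gives Liouville's formula
\begin{equation}\label{liouville}
\pd_k\log\det(I+Du)=\Big(\sum_iD_iA_{ik}\Big)\circ G .
\end{equation}

\subsection{The Monge--Amp\`ere equation}

We take the formal adjoint $\pdb^*$ with respect to the K\"ahler metric and the measure $|\Omega\wedge\bar\Omega|$. This is the usual adjoint when the metric is Ricci-flat. Put
\[
\Omega_\Phi=\bigwedge_j\Big(dw_j-\sum_k\Phi_{jk}\pdb x_k\Big),\qquad J=\frac{\det(I+Du)}{\det(I-\ep g\nabla u)} .
\]
The relation between $\pdb^*\Phi$ and $d\Omega_\Phi$ below is classical \cite{Tian,Tod}.

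\begin{lemma}\label{lem:TT}
Let $\Phi$ be a MC solution with gauge $G=\id+u$.
\begin{enumerate}
\item The following are equivalent: $\Phi\lrcorner\,\omega=0$; $\Phi=\Phi^T$; $A=A^T$; $u=\nabla h$ for a series $h$.
\item $\Omega_\Phi=(J\circ G^{-1})\,dW$, where $dW=dW_1\wedge\dots\wedge dW_n$.
\item If $\Phi\lrcorner\,\omega=0$, the following are equivalent: $\pdb^*\Phi=0$; $\nabla J=0$; $d\Omega_\Phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\iota_{\check\pd_j}\omega=i\,\pdb x_j$, \eqref{skew} and \eqref{gauge}.

For (2), the form $\Omega_\Phi$ is a multiple of $dW$, and $\Omega_\Phi\wedge\bar\Omega=\Omega\wedge\bar\Omega$. From $\bar w=\ep^{-1}\nabla\phi-w$ we get
\[
G^*(\Omega\wedge\bar\Omega)=\det(I+Du)\,\Omega\wedge\bar\Omega,\qquad G^*(dW\wedge\bar\Omega)=\det(I-\ep g\nabla u)\,\Omega\wedge\bar\Omega .
\]
Hence $\Omega\wedge\bar\Omega=(J\circ G^{-1})\,dW\wedge\bar\Omega$, which proves (2).

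For (3), the matrix of $\Phi$ in the frame $d\bar w_k\otimes\check\pd_j$ is $K=\ep\Phi g$. Symmetry of $\Phi$ gives $gKg^{-1}=K^T$. So the pointwise product of $\Phi$ with $\pdb(\sum v_i\check\pd_i)$ is a constant times $\sum K_{li}\check\pd_l\bar v_i$. Therefore $\pdb^*\Phi=0$ if and only if $\sum_l\check\pd_lK_{li}=0$ for all $i$. This sum is the divergence of $Z_i=\pd/\pd\bar w_i+\sum_lK_{li}\check\pd_l$ with respect to $\Omega\wedge\bar\Omega$. The $Z_i$ span the same distribution as the $Y_k$ and preserve $dW\wedge\bar\Omega$, so the divergence equals $Z_i\log(J\circ G^{-1})$. It vanishes for all $i$ exactly when $\nabla J=0$. By (2) this is equivalent to $d\Omega_\Phi=0$.
\end{proof}

Thus every solution of \eqref{MAe} defines a Tian--Todorov solution. The equation is triangular. Suppose that a polynomial $h^{<j}$ of degree less than $j$ in $t$ solves it modulo $t^j$, and write
\begin{equation}\label{defE}
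\log J=t^j\sum_mE_mz^m+O(t^{j+1})\qquad\text{for }u=\nabla h^{<j}.
\end{equation}
Then $h^{<j}+t^j\sum h_{m,j}z^m$ solves \eqref{MAe} modulo $t^{j+1}$ if and only if
\begin{equation}\label{tri}
L_mh_{m,j}=-E_m\ \text{ for all }m,\qquad L_m:=\pd_m+\ep\sum g_{kl}\pd_k\pd_l .
\end{equation}
Note that $(L_mf)z^m=\sum_k\check\pd_k\pd_k(fz^m)$. Up to a constant, $L_m$ is the Laplacian on the $m$-th Fourier mode, that is, a conjugated Witten Laplacian. Replacing $g$ by $0$ gives the triangular form of \eqref{MA0}.

\section{Scattering diagrams as piecewise affine solutions}\label{sec:diag}

\subsection{Walls and path ordered products}

\begin{definition}
A \emph{wall} is a triple $(P,\nu,F)$. Here $P$ is a convex polyhedron of codimension one, $\nu\in N_\real\setminus\{0\}$ is conormal to $P$, and $F\in t\,\comp[M\cap\nu^\perp][[t]]$. Crossing $P$ in the direction in which $\nu$ increases applies the automorphism
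\[
\Theta_P=\exp(FD_\nu):\ f\mapsto f\circ(\id+\nu F).
\]
A \emph{scattering diagram} $\sD$ is a collection of walls, only finitely many of which are nontrivial modulo each power of $t$. It is \emph{consistent} in $U$ if path ordered products along generic paths in $U$ depend only on the end points. It is \emph{normalized} if $\langle F\rangle=0$ for all walls. Its \emph{current} is the matrix of measures
\[
T(\sD)=-\sum_{(P,\nu,F)}F\;\nu\otimes\nu\;\delta_P ,
\]
where $\delta_P$ is the restriction to $P$ of the Dirac measure of an affine function which vanishes on $P$ and has differential $\nu$. Diagrams with the same current in $U$ are called \emph{equivalent}.
\end{definition}

The walls of \cite{CLM} are the normalized walls which are rational and whose exponents lie on one ray. Any normalized wall is a superposition of walls with exponents on one ray. We do not impose rationality, since by Theorem \ref{intro2} irrational walls also occur as limits. For $n=2$ a nontrivial normalized wall automatically has rational slope.

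Fix a base point on none of the hyperplanes spanned by the walls. If $\sD$ is consistent, write the path ordered product from the base point to $x$ as $f\mapsto f\circ G_x^{-1}$. Modulo each power of $t$, the map $x\mapsto G_x$ is locally constant off finitely many hyperplanes. At a generic point of such a hyperplane its two values are related by
\begin{equation}\label{jump}
G_+=(\id-\nu F)\circ G_- ,
\end{equation}
where $F$ is the total wall function at that point. Conversely, if some piecewise constant $G$ satisfies \eqref{jump}, then $\sD$ is consistent. We call such a $G=\id+u$ a \emph{gauge} of $\sD$ if moreover $\det(I+Du)=1$.

\subsection{The potential of a consistent diagram}

\begin{lemma}\label{lem:jump}
Let $G_\pm=\id+u_\pm$ be independent of $x$, with $\det(I+Du_-)=1$, and let $\nu\ne0$. Then \eqref{jump} holds for some $F\in t\,\comp[M\cap\nu^\perp][[t]]$ if and only if $u_+-u_-$ is a scalar series times $\nu$ and $\det(I+Du_+)=1$. In this case $\langle u_+-u_-\rangle=-\nu\langle F\rangle$.
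\end{lemma}

\begin{proof}
The equality $u_+-u_-=\nu f$ is equivalent to \eqref{jump} with $F=-f\circ G_-^{-1}$. The Jacobian determinant of $\id-\nu F$ is $1-D_\nu F$. It equals $1$ exactly when all modes of $F$ lie in $\nu^\perp$. The last claim follows from \eqref{CT}.
\end{proof}

A function is \emph{piecewise affine} if it is continuous and is affine on each component of the complement of finitely many hyperplanes. For a series the hyperplanes may depend on the coefficient.

\begin{prop}\label{prop:dict}
The gauges of consistent scattering diagrams in $U$ are exactly the maps $\id+\nabla h$, where $h$ is a piecewise affine series solving \eqref{MA0} almost everywhere. The \emph{potential} $h$ determines the diagram up to equivalence. The diagram is equivalent to a normalized one if and only if $\langle h\rangle$ is affine.
\end{prop}

\begin{proof}
By Lemma \ref{lem:jump}, the path ordered products of a consistent diagram form a gauge. The jumps of any gauge $u$ are conormal to the walls. Hence $\sum u_kdx_k$ is closed as a current, and $u=\nabla h$ with $h$ piecewise affine.

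Conversely, let $h$ be a piecewise affine solution. By continuity of $h$, the jumps of $\nabla h$ are conormal. So Lemma \ref{lem:jump} gives \eqref{jump} at a generic point of each hyperplane. The coefficient $F_j$ of $t^j$ in $F$ is constant on each facet $P$ of the finite arrangement attached to $h$ modulo $t^{j+1}$, and vanishes on other hyperplanes. Since $(\id-\nu F)\circ(\id-\nu F')=\id-\nu(F+F')$, the walls $(P,\nu,t^jF_j)$ form a scattering diagram with gauge $\id+\nabla h$. The last claim follows from the last claim of Lemma \ref{lem:jump}.
\end{proof}

\begin{example}
Let $n=2$, $m_1=(-1,0)$, $m_2=(0,-1)$, and write $a^+=\max(a,0)$. Then
\[
h=-t\,(x_2^+z^{m_1}+x_1^+z^{m_2})-t^2\min(x_1,x_2)^+z^{m_1+m_2}
\]
solves \eqref{MA0} modulo $t^3$. The first term describes two walls along the axes. The kink of the second term along the positive diagonal is the first scattered wall.
\end{example}

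\section{Semi-classical limits of Maurer--Cartan solutions}\label{sec:limits}

\subsection{Admissible families}

We consider families indexed by a set of values of $\ep$ accumulating at $0$, and usually omit the index.

\begin{definition}\label{def:adm}
A family of MC solutions with gauges $\id+u$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $u$ and $\ep\Phi$ are bounded in $L^\infty_\loc(U)$, and
\item[(A2)] $\Phi-\Phi^T\to0$ and $J\to1$ in $L^1_\loc(U)$.
\end{enumerate}
A \emph{semi-classical limit} is a local weak-$*$ limit of $u$ along a sequence $\ep\to0$. The family has \emph{finitely many chambers} if for each $j$ there is a dense open set $U^{(j)}\subset U$ with finitely many components such that $\Phi\to0$ modulo $t^{j+1}$ in $L^1_\loc(U^{(j)})$.
\end{definition}

By Lemma \ref{lem:TT}, condition (A2) says that $\Phi$ is asymptotically polarized and that $\Omega_\Phi$ is asymptotic to the holomorphic volume form $dW$.

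\begin{remark}
Both halves of (A2) are needed. Let $\psi$ be a smooth step function, $\ell$ a nonconstant affine function, and $u=-t\,\psi(\ell/\sqrt\ep)z^m\nu$ with $\nu\neq0$. Then (A1) holds. The first half of (A2) holds exactly when $\nu$ is proportional to $d\ell$, and the second exactly when $(m,\nu)=0$. The limit is a scattering diagram only if both hold.
\end{remark}

We use the weak continuity of minors \cite{Ball}: if $f_1,\dots,f_r$ converge weakly in $W^{1,p}_\loc$ for all $p<\infty$, then $df_1\wedge\dots\wedge df_r$ converges weakly in every $L^p_\loc$, $p<\infty$, to the corresponding product for the limits. We need the following standard variant.

\begin{lemma}\label{lem:wedge}
Let $\alpha_1,\dots,\alpha_r$ be sequences of $1$-forms converging weak-$*$ in $L^\infty_\loc$, with $d\alpha_i$ bounded in $L^1_\loc$. Then $\alpha_1\wedge\dots\wedge\alpha_r$ converges weak-$*$ to the wedge product of the limits.
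\end{lemma}

\begin{proof}
After multiplying by a cutoff we may assume that the supports lie in a fixed compact set. Let $\Gamma$ be convolution with the fundamental solution of the Euclidean Hodge Laplacian. Then $\alpha_i=df_i+\beta_i$ with $f_i=d^*\Gamma\alpha_i$ and $\beta_i=d^*\Gamma d\alpha_i$. By the Calder\'on--Zygmund inequality, $f_i$ is bounded in $W^{1,p}_\loc$ for all $p<\infty$, so $\beta_i$ is bounded in $L^p_\loc$. Moreover $\beta_i$ is precompact in $L^1_\loc$, being the convolution of a locally integrable kernel with a sequence bounded in $L^1$. So along a subsequence $f_i$ converges weakly in every $W^{1,p}_\loc$ and $\beta_i$ converges strongly in every $L^p_\loc$. Now expand the product and use the weak continuity of minors.
\end{proof}

We also note that, whenever $u$ and $\ep\nabla u$ are locally bounded,
\begin{equation}\label{weak1}
\det(I-\ep g\nabla u)\rightharpoonup1 .
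\end{equation}
Indeed, this determinant is $\det g$ times the Jacobian of $\nabla\phi-\ep u$, and $\ep u\rightharpoonup0$ in $W^{1,\infty}_\loc$.

\begin{lemma}\label{lem:TTadm}
A family of Tian--Todorov solutions with locally bounded gauges $G$ is admissible after $G$ is replaced by $G\circ\sigma^{-1}$, for a bounded family $\sigma$ independent of $x$. For every semi-classical limit $\nabla h$ of the new gauges, $\langle h\rangle$ is smooth.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:TT}, $u=\nabla h^\ep$ and $J=c$ is independent of $x$. We show by induction on the order in $t$ that $c$ and all $\ep^k\nabla^ku$ are locally bounded. The coefficient of $z^mt^j$ in $\det(I+Du)=c\det(I-\ep g\nabla u)$ reads
\[
L_mh^\ep_{m,j}=c_{m,j}+R,
\]
where $R$ is a polynomial in the lower order coefficients of $u$, $\ep g\nabla u$ and $c$. Integrating against a test function shows that $c_{m,j}$ is bounded. The function $y\mapsto\ep^{-1}(h^\ep_{m,j}(x_0+\ep y)-h^\ep_{m,j}(x_0))$ is bounded on the unit ball. It solves a uniformly elliptic equation whose coefficients and right hand side are bounded in every $C^k$. Interior Schauder estimates \cite[Ch.~6]{GT} complete the induction. By \eqref{gauge} and \eqref{cayley}, (A1) follows.

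Next we choose $\sigma=\id+v$ with $\det(I+Dv)=c/\langle c\rangle$, order by order. For $m\neq0$ this prescribes $(m,v_{m,j})$ in terms of $c$ and lower orders. For $m=0$ there is no condition, by \eqref{CT}. The coefficients of $v$ can be taken polynomial in those of $c$. The gauge $G\circ\sigma^{-1}$ still satisfies (A1) and has $J=\langle c\rangle$. Denote its potential again by $h^\ep$. Taking zero modes and using \eqref{CT} gives
\begin{equation}\label{zeromode}
\langle\det(I-\ep g\nabla^2h^\ep)\rangle=\langle c\rangle^{-1}.
\end{equation}
By \eqref{weak1} we get $\langle c\rangle\to1$, which proves (A2).

Finally, a $k\times k$ minor of $\nabla^2h^\ep$ with $k\geq2$ is a multiple of the sum of the products $\prod_a\pd_{i_a}\pd_{j_a}h^\ep$, alternated over the $i$'s and over the $j$'s. Pair it with a test function $\chi$ and integrate by parts in $x_{i_1}$ and then in $x_{j_2}$. By antisymmetry only the terms
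\[
\int\pd_{i_1}\pd_{j_2}\chi\;\pd_{j_1}h^\ep\;\pd_{i_2}h^\ep\prod_{a\ge3}\pd_{i_a}\pd_{j_a}h^\ep=O(\ep^{2-k})
\]
survive. Dividing \eqref{zeromode} by $\ep$, we see that $\tr(g\nabla^2\langle h^\ep\rangle)$ differs from a constant by a distribution tending to $0$. Hence $\tr(g\nabla^2\langle h\rangle)$ is constant, and $\langle h\rangle$ is smooth by elliptic regularity.
\end{proof}

\subsection{Classification of the limits}

\begin{theorem}\label{thm:limits}
\begin{enumerate}
\item Every admissible family has a semi-classical limit. The limits of admissible families are exactly the $\nabla h$, where $h$ is a locally Lipschitz series solving \eqref{MA0} almost everywhere.
\item If in addition $\Phi$ is bounded in $L^1_\loc$, then $\nabla h$ has locally bounded variation. Modulo each power of $t$, at $\mathcal H^{n-1}$-almost every point of the jump set, with conormal $\nu$, the two traces satisfy \eqref{jump} with all modes of $F$ in $\nu^\perp$.
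\item If an admissible family has finitely many chambers, then every semi-classical limit is the gauge of a consistent scattering diagram.
\item These statements apply to Tian--Todorov solutions with locally bounded gauges, chosen as in Lemma \ref{lem:TTadm}. For them the diagram in (3) can be taken normalized.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Limits exist by (A1) and a diagonal argument. By \eqref{cayley}, \eqref{skew} and \eqref{gauge}, $\ep\nabla u$ is locally bounded and $\nabla u-(\nabla u)^T\to0$ in $L^1_\loc$. So a limit has the form $\nabla h$ with $h$ locally Lipschitz. Write $u=\sum_au_az^{m_a}t^{j_a}$ and view each $u_a$ as a $1$-form. Sylvester's determinant identity gives
\[
\det(I+Du)=\sum_{r\geq 0}\ \sum_{a_1<\dots<a_r}(u_{a_1}\wedge\dots\wedge u_{a_r})(m_{a_1},\dots,m_{a_r})\prod_{i}z^{m_{a_i}}t^{j_{a_i}} .
\]
By Lemma \ref{lem:wedge} this converges weakly to $\det(I+D\nabla h)$. It also equals $J\det(I-\ep g\nabla u)$, which tends weakly to $1$ by (A2) and \eqref{weak1}. Hence $h$ solves \eqref{MA0}.

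Conversely, let $h$ be a locally Lipschitz solution. Multiply it by cutoffs exhausting $U$, mollify at scale $\sqrt\ep$, and let $u$ be the gradient. Then $u\to\nabla h$ locally boundedly and almost everywhere, and $\ep\nabla u=O(\sqrt\ep)$ locally. The MC solutions defined by $u$ are symmetric and have $J\to1$, so they are admissible.

(2) By \eqref{cayley} and \eqref{gauge}, $\nabla u$ is bounded in $L^1_\loc$, so $\nabla h\in BV_\loc$. By the structure theorem \cite[\S3.7]{AFP}, the jump set is countably rectifiable and the restriction of $\nabla^2h$ to it is $(u_+-u_-)\otimes\nu\,\mathcal H^{n-1}$. This matrix is symmetric, so $u_+-u_-$ is a multiple of $\nu$. The traces $u_\pm$ are approximate limits of $\nabla h$, so $\det(I+Du_\pm)=1$. Now apply Lemma \ref{lem:jump}.

(3) Modulo $t^{j+1}$, we have $\nabla u\to0$ on $U^{(j)}$, so $h$ is affine on each component of $U^{(j)}$. Let $f$ be the real or imaginary part of a coefficient of $h$ of order at most $j$. By density and continuity, there are finitely many distinct affine functions $\lambda_a$ such that $f$ agrees with one of them at every point. On each component of the complement of the sets $\{\lambda_a=\lambda_b\}$, $a\ne b$, continuity forces a single choice. Thus $h$ is piecewise affine, and Proposition \ref{prop:dict} applies.

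(4) By Lemma \ref{lem:TTadm}, $\langle h\rangle$ is smooth. A smooth piecewise affine function is affine, so Proposition \ref{prop:dict} gives the claim.
\end{proof}

\subsection{Relation with Assumptions I and II}

\begin{prop}\label{prop:compare}
A solution satisfying Assumption I of \cite{CLM} is represented by an admissible family with finitely many chambers. Under Assumption II, its semi-classical limit is a gauge of the diagram defined in \cite{CLM}.
\end{prop}

\begin{proof}
In \cite{CLM} the MC equation is imposed modulo exponentially small terms. The quotient dgLa used there has no cohomology in positive degrees, so the solution has the form $e^\varphi*0$. Lifting $\varphi$ gives an exact solution $\Phi$ representing it.

Truncate at a fixed order in $t$, and choose $n$ independent directions transversal to the walls $P_a$ which occur. By Assumption I and the definition of asymptotic support, $\Phi=\sum_a\Psi^{(a)}+R$. Here $\Psi^{(a)}$ is $\nu_a\otimes\nu_a$ times a scalar series with modes in $\nu_a^\perp$, and is exponentially small off $P_a$, while $R$ is exponentially small off all the walls. Locally uniformly for segments $\gamma$ in the chosen directions,
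\[
\int_\gamma|\Psi^{(a)}|=O(1),\qquad\int_\gamma|R|=O(\hp^{1/2}),\qquad\int_\gamma|\nabla\Phi|=O(\hp^{-1/2}).
\]
Hence $\Phi=O(\hp^{-1/2})$. It follows that the integrals over $\gamma$ of $|A-\Phi|$, $|\Phi-\Phi^T|$ and $|\sum_iD_iA_{ik}|$ are $O(\hp^{1/2})$. Let $u$ vanish at a base point off the walls, and integrate \eqref{gauge} and \eqref{liouville} along polygonal paths. This shows that $u$ is locally bounded and that $J=1+O(\hp^{1/2})$. So the family is admissible, and it has finitely many chambers.

Along a short segment $\gamma$ crossing $P_a$, the vector fields occurring in $\Psi^{(a)}$ commute. So the transition of the gauge along $\gamma$ is $\exp(-\int_\gamma\Psi^{(a)})+O(\hp^{1/2})$. Under Assumption II it converges to the factor attached to $P_a$ in \cite{CLM}.
\end{proof}

\section{Asymptotic analysis near intersecting walls}\label{sec:analysis}

Put $\delta=\sqrt\ep$. Let $\tau$ be a nonconstant affine function, let $\HH=\{\tau\ge0\}$, and let $V\subset\HH$ be convex and relatively open. A family of smooth functions on $V$ is \emph{tempered} if each $C^p$ norm on each compact set is $O(\delta^{-C})$ for some $C$. It is \emph{negligible} if each such norm is $O(e^{-c/\ep})$ for some $c>0$. We will use the interpolation inequality $\|f\|_{C^p}^2\le C\|f\|_{C^0}\|f\|_{C^{2p}}$ on convex bodies.

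The results of this section also hold in the \emph{inviscid case}, where $g$ is replaced by $0$ in $L_m$ and $J$, and $\delta$ is kept as the small parameter. The proofs are the same, except that Lemma \ref{lem:barrier} then follows by integration along lines.

\subsection{Functions with polyhedral layers}

The following class plays the role of the forms with asymptotic support of \cite{CLM}. Here membership in it will be proved and not assumed.

\begin{definition}
An \emph{amplitude} is a smooth function $a(x,\xi)$ on $M_\real\times\real^r$ such that, for all $\alpha,\beta,p$ and locally uniformly in $x$,
\[
|\pd_x^\alpha\pd_\xi^\beta a|\le C\prod_{i:\,\beta_i>0}(1+|\xi_i|)^{-p}.
\]
It \emph{decays in} $\xi_i$ if the factor $(1+|\xi_i|)^{-p}$ can be included also when $\beta_i=0$. Given affine functions $\ell=(\ell_1,\dots,\ell_r)$, possibly dependent or constant, put $[a]=a(x,\ell(x)/\delta)$.

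Let $S$ be the $\comp[\delta]$-span of all $[a]$. For $m\ne0$, let $S_m$ be the span of those $[a]$ for which $a$ decays in some $\xi_i$ with $\pd_m\ell_i\neq0$, and put $T_m=S+\delta^{-1}S_m$. Let $\cS$, respectively $\cT_m$, consist of the families on $V$ which, for every $p$ and every compact $K\subset V$, differ from an element of $S$, respectively $T_m$, by $O(\delta^p)$ in $C^p(K)$.
\end{definition}

Concatenating the lists $\ell$ shows that $\cS$ is an algebra and that $\cT_m$ is an $\cS$-module. The chain rule gives
\begin{equation}\label{rules}
\delta\,\pd_k\cS\subset\cS,\qquad\pd_m\cS\subset\cT_m .
\end{equation}
Elements of $\cS$ are tempered and locally bounded. They converge in $L^1_\loc$ as $\delta\to0$, by dominated convergence.

\begin{lemma}\label{lem:moll}
Let $f$ be piecewise affine, let $\rho\in C_c^\infty$, and let $\rho_\delta$ be its $L^1$-preserving rescaling by $\delta$. Then $f*\rho_\delta$ and its first derivatives lie in $S$.
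\end{lemma}

\begin{proof}
Let $\mathsf h$ be the Heaviside function. Both $f$ and $\pd_kf$ are sums of terms $\lambda\prod_{i=1}^r\mathsf h(\ell_i)$ with $\lambda$ affine. We may assume that the $d\ell_i$ are independent, by the relations of Varchenko--Gelfand \cite{VG}. Indeed, if $\sum c_i\ell_i$ is a constant $\le0$ and not all $c_i$ vanish, then
\[
\prod_{c_i\ge0}\mathsf h(\ell_i)\prod_{c_i<0}(1-\mathsf h(\ell_i))=0
\]
almost everywhere, which expresses the full product through shorter ones.

For independent $d\ell_i$, the convolution of $\prod\mathsf h(\ell_i)$ with $\rho_\delta$ is $a(\ell/\delta)$, where $a$ is the distribution function of the push-forward of $\rho$ to $\real^r$. This push-forward is smooth and compactly supported, so $a$ is an amplitude. The factor $\lambda$ is handled by writing $\lambda(x-\delta y)=\lambda(x)-\delta\,d\lambda(y)$.
\end{proof}

\subsection{The linear equation}

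Fix $m$ with $\pd_m\tau<0$, and assume that $(V+\real_{\ge0}m)\cap\HH\subset V$. Put $s=\tau/|\pd_m\tau|$ and $y=x+sm\in\pd\HH$. Then $\pd_ms=-1$ and $\pd_my=0$. A \emph{cylinder} at a point $x_0\in V$ with coordinates $(s_0,y_0)$ is a set
\[
Z=\{|y-y_0|\le r,\ 0\le s\le s_0+r\}.
\]
It lies in $V$ when $r$ is small.

\begin{lemma}\label{lem:barrier}
There are a compact convex neighborhood $Z'$ of $x_0$ in $\HH$ and constants $C,c>0$ such that, for small $\ep$ and every smooth $f$ on $Z$,
\[
\sup_{Z'}|f|\le C\Big(\sup_Z|L_mf|+\sup_{Z\cap\pd\HH}|f|+e^{-c/\ep}\sup_Z|f|\Big).
\]
\end{lemma}

\begin{proof}
We may take $f$ real. Let $q=(s_0+r)r^{-2}|y-y_0|^2+s-s_0-r$. Then $q\ge0$ on $\pd Z\setminus\pd\HH$ and $q(x_0)=-r$. For a small fixed $\kappa>0$ and small $\ep$,
\[
L_me^{\kappa q/\ep}=\ep^{-1}\kappa\big(-1+\kappa\,g(dq,dq)+\ep\tr(g\nabla^2q)\big)e^{\kappa q/\ep}\le0\quad\text{on }Z .
\]
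Let $\mu$ be the sum of the first two suprema on the right of the claimed inequality. The maximum principle gives $\pm f\le\mu(1+s)+e^{\kappa q/\ep}\sup_Z|f|$. Take $Z'=Z\cap\{q\le-r/2\}$.
\end{proof}

For an amplitude $a$ we have
\begin{equation}\label{lift}
L_m[a]\in\delta^{-1}\sum_i(\pd_m\ell_i)[\pd_{\xi_i}a]+[\cL a]+\delta S,\qquad \cL=\pd_m+\sum_{i,k}g_x(d\ell_i,d\ell_k)\pd_{\xi_i}\pd_{\xi_k}.
\end{equation}
The operator $\cL$ is a possibly degenerate heat operator, with time running in the direction $-m$.

\begin{lemma}\label{lem:heat}
Let $\ell_0$ be affine with $\pd_m\ell_0=-1$, and let $a^0,b$ be amplitudes. There is an amplitude $a$ with $\cL a=b$ for $\ell_0(x)\ge0$ and $a=a^0$ for $\ell_0(x)=0$.
\end{lemma}

\begin{proof}
Let $\zeta_{x,\sigma}$ be a centered Gaussian vector with covariance matrix $2\int_0^\sigma g_{x+\sigma'm}(d\ell_i,d\ell_k)\,d\sigma'$. For $\ell_0=\ell_0(x)\ge0$ put
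\[
a(x,\xi)=\mathbb E\,a^0(x+\ell_0m,\ \xi+\zeta_{x,\ell_0})-\int_0^{\ell_0}\mathbb E\,b(x+\sigma m,\ \xi+\zeta_{x,\sigma})\,d\sigma .
\]
This is Duhamel's formula along the lines parallel to $m$. Differentiating a Gaussian average with respect to a parameter in its covariance $C$ amounts to applying $\frac12\sum\dot C_{ik}\pd_{\xi_i}\pd_{\xi_k}$, even if $C$ is degenerate. Since Gaussians have all moments, $a$ satisfies the amplitude estimates up to $\ell_0=0$. Extend it to $\ell_0<0$ by Seeley's operator \cite{See}. That operator is linear, acts only on $x$, and is locally bounded in every $C^p$, so it preserves the estimates.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $f$ be tempered on $V$. If $L_mf\in\cT_m$ and $f$ agrees on $V\cap\pd\HH$ with an element of $\cS$, then $f\in\cS$.
\end{lemma}

\begin{proof}
We first show that for $e\in T_m$ and $f^0\in S$ there is $f'\in S$ with
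\begin{equation}\label{param}
L_mf'-e\in\delta T_m\ \text{ on }\HH,\qquad f'=f^0\ \text{ on }\pd\HH .
\end{equation}
We ignore the boundary condition in the first two steps.

\emph{Step 1.} Let $e=[b]$. Solve $\cL a=b$ over $\HH$ by Lemma \ref{lem:heat}. By \eqref{lift}, $L_m[a]-e\in\delta^{-1}S_m+\delta S$. So it remains to treat sources in $\delta^{-1}S_m$.

\emph{Step 2.} Let $e=\delta^{-1}[b]$, where $b$ decays in $\xi_1$ and, after rescaling, $\pd_m\ell_1=-1$. Subtracting multiples of $\ell_1$ from the other $\ell_i$, we arrange that $\pd_m\ell_i=0$ for $i\ge2$. This replaces $b$ by $b(x,\xi_1,\xi_2+c_2\xi_1,\dots)$, which is again an amplitude because of the decay in $\xi_1$.

Let $\psi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[
\bar b=\int_\real b\,d\xi_1,\qquad a_1=-\int_{-\infty}^{\xi_1}(b-\bar b\,\psi')\,d\xi_1 .
\]
Then $a_1$ decays in $\xi_1$. Let $a_2(x,\xi_2,\dots,\xi_r)$ solve $\cL a_2=0$ for $\ell_1\ge0$, with $a_2=\bar b$ for $\ell_1=0$. We can write $a_2-\bar b=\ell_1(x)a_3$ with $a_3$ an amplitude. By \eqref{lift},
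\[
L_m[a_1-a_2\psi(\xi_1)]-e\in[a_3\,\xi_1\psi'(\xi_1)]-[\psi(\xi_1)\cL a_2]+S_m+\delta S .
\]
The first term lies in $S_m$ and the second vanishes identically. So the error lies in $S_m+\delta S=\delta T_m$.

\emph{Step 3.} To correct the boundary values by some $[a^0]$, subtract multiples of $\tau$ from the $\ell_i$ so that all $\pd_m\ell_i=0$. This does not change $[a^0]$ on $\pd\HH$. Solve $\cL a=0$ over $\HH$ with $a=a^0$ over $\pd\HH$. Then $L_m[a]\in\delta S$. This proves \eqref{param}.

Now fix a cylinder $Z\subset V$ at $x_0$ and a large integer $p'$. Approximating the data of $f$ and iterating \eqref{param}, we get $f'\in S$ such that $L_m(f-f')=O(\delta^{p'})$ on $Z$ and $f-f'=O(\delta^{p'})$ on $Z\cap\pd\HH$. By Lemma \ref{lem:barrier}, $f-f'=O(\delta^{p'})$ on $Z'$. Also $f-f'=O(\delta^{-C})$ in $C^{2p}(Z)$, with an exponent $C$ which depends on $p$ but not on $p'$. For large $p'$, interpolation gives $f-f'=O(\delta^p)$ in $C^p(Z')$. A partition of unity finishes the proof.
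\end{proof}

\subsection{The nonlinear terms}

Equation \eqref{tri} expresses $h_{m,j}$ through gradients of lower order terms, so it seems to lose a factor $\delta^{-1}$ at each order. The loss could only come from walls parallel to $m$. The symmetry of $A$ shows that these contributions cancel.

\begin{lemma}\label{lem:cancel}
Suppose that $u=\nabla h^{<j}$ in \eqref{defE} has coefficients in $\cS$. Then $E_m\in\cS$, and $\nabla E_m\in\cT_m$ for $m\ne0$.
\end{lemma}

\begin{proof}
By \eqref{rules}, $\ep\nabla u$ has coefficients in $\delta\cS$. Hence $E_m\in\cS$, and $\nabla\log\det(I-\ep g\nabla u)$ has coefficients in $\cS$. By \eqref{liouville},
\[
(\pd_k\log J)\circ G^{-1}\equiv\sum_iD_iA_{ik}
\]
modulo series with coefficients in $\cS$. The coefficient of $z^mt^j$ on the left is $\pd_kE_m$. On the right it is $\sum_im_i(A_{m,j})_{ik}$, which equals $(A_{m,j}\,m)_k$ because $A$ is symmetric. But $Am=(\pd_mu)\circ G^{-1}$ has all its coefficients in $\cT_m$, by \eqref{rules}.
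\end{proof}

\begin{lemma}\label{lem:current}
Let $u=\nabla h$ have coefficients in $\cS$. Suppose that $\det(I+Du)\to1$ locally uniformly and that $\id+u$ converges in $L^1_\loc$ to a gauge of a scattering diagram $\sD$. Then, in the interior of $V$, $A=\nabla u\circ G^{-1}$ is bounded in $L^1_\loc$ and converges weakly as measures to $T(\sD)$. On each compact set and at each order, $A\to0$ locally in $L^1$ off finitely many hyperplanes.
\end{lemma}

\begin{proof}
Fix a compact set and truncate in $t$. Write $u=[a]+\delta v+O(\delta)$ in $C^1$, where $a$ has amplitudes as coefficients and $v$ has coefficients in $S$. Every $f\in S$ satisfies
\[
|\nabla f|\le C+C\sum_H\delta^{-1}(1+\mathrm{dist}(x,H)/\delta)^{-2},
\]
with a finite sum over hyperplanes. So $A$ is bounded in $L^1$, and replacing $u$ by $[a]$ changes $A$ by $o(1)$ in $L^1$. Consider the hyperplanes of $[a]$ and of $\sD$. By the same bound, the limiting mass of $A$ within distance $r$ of their pairwise intersections is $O(r)$. Hence it suffices to work near a point lying on at most one of them.

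Near such a point we replace by $\pm\infty$ the variables $\xi_i$ for which $\ell_i$ does not vanish, at a cost $O(\delta^\infty)$. If the point lies on no hyperplane, what remains is the constant gauge of $\sD$, so $A\to0$.

Otherwise we are left with $a(x,\ell/\delta)$, where $H=\{\ell=0\}$ and $\nu=d\ell$. For $\pm\ell(x)\ge0$, the limit $a(x,\pm\infty)$ is the constant value $u_\pm$ of the gauge. Thus $[\pd_xa]\to0$ in $L^1$, and $A$ converges to $\delta_H$ times
\[
\Big(\int_\real\pd_\xi a\circ(\id+a)^{-1}\,d\xi\Big)\otimes\nu .
\]
Fix $x\in H$ and $\xi$, and choose points $x_\delta\to x$ with $\ell(x_\delta)=\delta\xi$. At these points $u\to a(x,\xi)$ and $\delta\nabla u\to\pd_\xi a\otimes\nu$. Therefore $\det(I+Da)=1$, and $\pd_\xi a$ is a multiple of $\nu$ by symmetry. Lemma \ref{lem:jump} gives $\id+a=(\id-\nu F_\xi)\circ G_-$ with $D_\nu F_\xi=0$. The integrand is then $-\nu\,\pd_\xi F_\xi$. Its integral is $-\nu F_{+\infty}$, and $F_{+\infty}$ is the wall function of $\sD$.
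\end{proof}

\section{Tian--Todorov solutions from scattering diagrams}\label{sec:exist}

\subsection{Scattering of incoming data}

Let $\cC\subset M_\real$ be a closed convex cone with $\pd_m\tau<0$ for all $m\in\cC\setminus\{0\}$. Assume that $V$ is bounded and that $(V+\cC)\cap\HH\subset V$. After adding a constant to $\tau$, any bounded set lies in such a $V$. Choose a compact convex $B\subset\HH$ with smooth boundary which contains $V$.

Let $b$ be a piecewise affine series on $\pd\HH$, divisible by $t$ and with modes in $\cC\setminus\{0\}$. Let $b^\delta=b*\rho_\delta$, for a compactly supported mollifier $\rho$ on $\pd\HH$. We extend $b^\delta$ to $M_\real$ by an affine projection $\pi$ onto $\pd\HH$, and consider the Dirichlet problem
\begin{equation}\label{dir}
\det(I+D\nabla h)=\det(I-\ep g\nabla^2h)\ \text{ in }B,\qquad h=b^\delta\ \text{ on }\pd B .
\end{equation}

\begin{lemma}\label{lem:dir}
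Problem \eqref{dir} has a unique solution in smooth series. Its modes lie in $\cC\setminus\{0\}$, and on $V$ the coefficients of $h$ and $\nabla h$ lie in $\cS$.
\end{lemma}

\begin{proof}
We argue by induction on $j$, using \eqref{tri}. The Dirichlet problem for $L_m$ has a unique smooth solution \cite[Ch.~6]{GT}. It vanishes unless $m$ is one of finitely many sums of modes of $b$. The maximum principle with barrier $1+s$, followed by Schauder estimates on balls and half-balls of radius $\ep$, bounds every $C^p(B)$ norm of $h_{m,j}$ by a power of $\ep^{-1}$.

By Lemmas \ref{lem:cancel}, \ref{lem:moll} and \ref{lem:linear}, $h_{m,j}\in\cS$. Hence $\ep\nabla^2h_{m,j}\in\cS$, and \eqref{tri} gives $\pd_mh_{m,j}\in\cS$. For $v$ parallel to $\pd\HH$ we have
\[
L_m(\pd_vh_{m,j})=-\pd_vE_m-\ep\tr\big((\pd_vg)\nabla^2h_{m,j}\big)\in\cT_m
\]
by Lemma \ref{lem:cancel}. The boundary value $\pd_vb^\delta_{m,j}$ lies in $S$. So $\pd_vh_{m,j}\in\cS$ by Lemma \ref{lem:linear}.
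\end{proof}

We write $\approx$ for equality up to negligible terms.

\begin{lemma}\label{lem:local}
For each $(m,j)$ there is a finite set $\mathscr H_{m,j}$ of hyperplanes parallel to $m$ such that $A_{m,j}$ and $\Phi_{m,j}$ are negligible on their complement in $V$.
\end{lemma}

\begin{proof}
We use induction on $j$. Consider a product of derivatives of at least two coefficients $A_{m_a,j_a}$ with $\sum(m_a,j_a)=(m,j)$. All factors are tempered. So the product is negligible off the intersections $\bigcap_aH_a$ with $H_a\in\mathscr H_{m_a,j_a}$. Each such intersection lies in a hyperplane parallel to $m$: either the $H_a$ coincide and are parallel to all $m_a$, or the intersection has codimension at least two. We put one such hyperplane into $\mathscr H_{m,j}$ for each intersection. We also add $Y+\real m$ for each of the finitely many hyperplanes $Y\subset\pd\HH$ along which $b$ modulo $t^{j+1}$ fails to be affine. By \eqref{cayley} it now suffices to treat $A_{m,j}$.

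Let $Z\subset V$ be a cylinder at $x_0$ which avoids these hyperplanes. By \eqref{liouville} and \eqref{MAe},
\[
\sum_iD_iA_{ik}=Y_k\log\det(I-\ep gA).
\]
Take the coefficient of $z^mt^j$ here and in $[Y_k,Y_l]=0$. The nonlinear terms are negligible on $Z$. So the symmetric matrix $a=A_{m,j}$ satisfies
\[
\pd_la_{ik}\approx\pd_ka_{il},\qquad a\,m+\ep\nabla\tr(ga)\approx0 .
\]
Let $y_0$ be the center of the base $Z\cap\pd\HH$, and put
\[
f(x)=\int_0^1(1-\sigma)\,a_{y_0+\sigma(x-y_0)}(x-y_0,x-y_0)\,d\sigma .
\]
This is the radial homotopy operator applied twice, so the first relation gives $\nabla^2f\approx a$. The second then gives $L_mf\approx c$ for a tempered constant $c$.

On the base, for small $\delta$, the tangential second derivatives of $h$ vanish modulo $t^{j+1}$. So do the tangential components of $A=\nabla^2h\circ G^{-1}$, and hence $f=0$ there. Thus $f+cs$ is tempered, vanishes on the base, and satisfies $L_m(f+cs)\approx0$. By Lemma \ref{lem:barrier} and interpolation it is negligible near $x_0$. Hence so is $a$.
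\end{proof}

\begin{theorem}\label{thm:cauchy}
Let $h^\ep$ solve \eqref{dir}, and let $\Phi^\ep$ be the associated Tian--Todorov solution.
\begin{enumerate}
\item Equation \eqref{MA0} has a unique locally Lipschitz solution $h^0$ on $V$ with boundary values $b$. It is the potential of a normalized consistent scattering diagram $\sD$.
\item The coefficients of $\nabla h^\ep$ lie in $\cS$ and converge to those of $\nabla h^0$ in $L^1_\loc$. In the interior of $V$, $\Phi^\ep$ is bounded in $L^1_\loc$ and converges weakly as measures to $T(\sD)$.
\item $\Phi^\ep_{m,j}$ is negligible off finitely many hyperplanes parallel to $m$. Modulo each power of $t$, $\nabla h^\ep-\nabla h^0$ is negligible off finitely many hyperplanes.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:dir}, $h^\ep$ converges to a locally Lipschitz series $h^0$ with boundary values $b$. The gradients converge boundedly in $L^1_\loc$, and $\ep\nabla^2h^\ep=O(\delta)$. So $h^0$ solves \eqref{MA0}. It is the only such solution, because \eqref{MA0} determines $\pd_mh_{m,j}$ from the lower orders. Here, as for $b$, we consider series with modes in $\cC\setminus\{0\}$. By Lemma \ref{lem:local} and \eqref{gauge}, $h^0$ is piecewise affine. Proposition \ref{prop:dict} gives (1). Since $\ep A=O(\delta)$, Lemma \ref{lem:current} and \eqref{cayley} give (2).

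The first claim of (3) is Lemma \ref{lem:local}. We prove the second by induction on the order $j$. Consider the chambers $C$ cut out of $V$ by all the hyperplanes of Lemma \ref{lem:local} of order at most $j$. By \eqref{gauge}, on $C$ and modulo $t^{j+1}$ we have $\nabla h^\ep\approx u_C^\ep$ and $\nabla h^0=u^0_C$, with $u_C^\ep$ and $u_C^0$ independent of $x$. Fix a mode $m$ and put $e_C=(u^\ep_C-u^0_C)_{m,j}$. We must show that $e_C\approx0$.

Let $C,C'$ be adjacent along a hyperplane $H$ which is not parallel to $m$. The transition $(\id+u^\ep_{C'})\circ(\id+u^\ep_C)^{-1}$ is obtained, up to negligible terms, by integrating \eqref{gauge} along a short generic segment crossing $H$. Its coefficient of $z^mt^j$ is a sum of iterated integrals of coefficients of $A$ whose modes add up to $m$. In each term some mode is not parallel to $H$, and the corresponding factor is negligible on the segment. So this coefficient is negligible, and the corresponding coefficient for $u^0$ is zero. It also equals $(u^\ep_{C'}-u^\ep_C)_{m,j}$ plus a polynomial in lower order terms. By induction, $e_C\approx e_{C'}$.

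A generic ray in the direction $m$ leads from any chamber to $\pd\HH$, crossing only such hyperplanes, one at a time. So we may assume that $C$ meets $\pd\HH$. Then the tangential components of $e_C$ are negligible, because $\nabla b^\delta=\nabla b$ at a generic point for small $\delta$. Finally $\det(I+Du^\ep_C)\approx1=\det(I+Du^0_C)$, which by induction gives $(m,e_C)\approx0$. Since $m$ is transversal to $\pd\HH$, we get $e_C\approx0$.
\end{proof}

By uniqueness, every consistent diagram in $M_\real$ with exponents in $\cC\setminus\{0\}$ is recovered by taking for $b$ the restriction of its potential. This includes the consistent completion of any finite set of initial walls with such exponents.

\begin{example}\label{ex:two}
Take two walls $(\{\ell_i=0\},d\ell_i,F_i)$ as in \cite{CLM}, where the modes of $F_i$ are positive multiples of $m_i$. Orient them so that $\pd_{m_2}\ell_1<0$ and $\pd_{m_1}\ell_2<0$. Let $\cC$ be spanned by $m_1,m_2$ and let $\tau=1+\ell_1+\ell_2$. The walls added by the Kontsevich--Soibelman theorem \cite{KS} lie in $\{\tau\ge1\}$. So the potential of the completed diagram restricts on $\pd\HH$ to
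\[
b=-F_1\ell_1^+-F_2\ell_2^+ .
\]
With these explicit data, Theorem \ref{thm:cauchy} produces the completion.
\end{example}

\subsection{Convergence of the series}

\begin{prop}\label{prop:conv}
Suppose that $(m,\nabla\phi)<0$ on $B$ for all $m\in\cC\setminus\{0\}$. Suppose also that $\sum R^{-|m|}r^j\sup_K|b_{m,j}|<\infty$ for some $R,r>0$ and some neighborhood $K$ of $\pi(B)$. Then for small $\ep$ the series $\Phi^\ep$ converges for $|t|<r$. Over the interior of $B$ it defines a complex structure with K\"ahler form $\omega$ and holomorphic volume form $\Omega_\Phi$.
\end{prop}

\begin{proof}
We regard \eqref{dir} as an equation for a function on $B\times N_\real/2\pi N$. It has the form $\mathsf Lh=Q(h)$, where
\[
\mathsf L=\sum_k\check\pd_k\pd_k=\ep^{-1}\sum_{k,l}\frac{\pd}{\pd w_k}(\nabla^2\phi)_{kl}\frac{\pd}{\pd\bar w_l}
\]
and $Q$ is a polynomial without constant or linear terms in the first and second derivatives of $h$. In the coordinates $(x,\theta)$, all coefficients and the ellipticity constant are controlled by powers of $\ep$.

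For $f$ vanishing on the boundary, integration by parts against the normalized measure $|\Omega\wedge\bar\Omega|$ gives $-\int\bar f\,\mathsf Lf\ge c\,\ep\|f\|^2_{H^1}$. Fix an integer $k>n$, so that $H^k$ is an algebra. By the Lax--Milgram lemma and elliptic estimates, the Dirichlet inverse $H^k\to H^{k+2}$ of $\mathsf L$ has norm $O(\ep^{-C})$.

Replace $z^m$ in the boundary data by $e^{(m,\eta)}z^m$, with $\eta\in N_\comp$ and $|\eta|<1$. Since $|z^m|\le e^{-c|m|/\ep}$ on $B$, the data are $O(e^{-c'/\ep})$ in $H^{k+2}$, uniformly for $|t|<r$. The contraction principle gives an exponentially small solution, holomorphic in $(\eta,t)$ and smooth in the interior by elliptic regularity. Its Taylor coefficients in $t$ solve the same linear Dirichlet problems as those of $h^\ep(x,w+\eta)$, so they agree.

Hence $u$ and $\nabla u$ converge, and are exponentially small, on the tube of width $1$ in the variable $w$ around each torus fibre. So $G$ has a holomorphic inverse near the fibre. By \eqref{gauge} and \eqref{cayley}, $\Phi$ is holomorphic in $t$ and exponentially small. It is therefore an integrable complex structure on which $\omega$ is positive, and Lemma \ref{lem:TT} gives the remaining claims.
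\end{proof}

\subsection{Arbitrary consistent diagrams}

If the exponents do not lie in a strictly convex cone, there is no common incoming hyperplane. We then smooth the diagram first and add the viscosity afterwards.

\begin{theorem}\label{thm:converse}
Let $\sD$ be a normalized scattering diagram which is consistent in a convex neighborhood of $\overline U$. There is a family of Tian--Todorov solutions on $U$, with bounded gauges and finitely many chambers, whose gauges converge in $L^1(U)$ to a gauge of $\sD$. The solutions are bounded in $L^1(U)$ and converge weakly as measures to $T(\sD)$.
\end{theorem}

\begin{proof}
Let $h^0$ be a potential of $\sD$. By Proposition \ref{prop:dict}, $\langle h^0\rangle$ is affine. In both inductions below we shrink the neighborhood of $\overline U$ at each order. The letter $\chi$ denotes a cutoff supported in the old neighborhood and equal to $1$ on the new one.

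\emph{Step 1: smooth solutions of \eqref{MA0}.} In this proof $\delta$ is independent of $\ep$, and we use the inviscid case of Section \ref{sec:analysis}. We construct solutions $h^\delta$ of \eqref{MA0} such that $\langle h^\delta\rangle=\langle h^0\rangle$, the coefficients of $\nabla h^\delta$ lie in $\cS$, and $\nabla h^\delta\to\nabla h^0$ in $L^1_\loc$.

Suppose this is done below order $j$. By \eqref{CT} we have $E_0=0$, so we may take $h^\delta_{0,j}=h^0_{0,j}$. For $m\ne0$ put
\[
\tilde h=h^0_{m,j}*\rho_\delta,\qquad e=\chi\,(E_m+\pd_m\tilde h),\qquad f(x)=\int_0^\infty e(x+\sigma m)\,d\sigma .
\]
Then $\pd_mf=-e$, so $h^\delta_{m,j}=\tilde h+f$ solves the next equation where $\chi=1$. By Lemmas \ref{lem:moll} and \ref{lem:cancel} and \eqref{rules}, $\nabla e\in\cT_m$. Apply Lemma \ref{lem:linear} to $\nabla f$ on a half-space with $\pd_m\tau<0$ containing the support of $\chi$ in its interior. This gives $\nabla f\in\cS$.

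By induction $E_m\to-\pd_mh^0_{m,j}$ in $L^1_\loc$. So $e$ and $f$ tend to $0$ in $L^1_\loc$. Being in $\cS$, $\nabla f$ converges in $L^1_\loc$, and its limit must be $0$. This completes the induction. Lemma \ref{lem:current} applies to the matrices $A^\delta$ of $h^\delta$.

\emph{Step 2: adding the viscosity.} Fix $\delta$. We find solutions $h^{\delta,\ep}$ of \eqref{MAe} with $h^{\delta,\ep}-h^\delta=O(\ep)$ in $C^\infty$ near $\overline U$. Suppose this is done below order $j$, and write $h^{\delta,\ep}_{m,j}=h^\delta_{m,j}+f$.

Let $m=0$. The zero mode of the left side of \eqref{MAe} is $1$ by \eqref{CT}, and $\langle h^\delta\rangle$ is affine. So the equation is $\tr(g\nabla^2f)=e$ with $e=O(\ep)$ in $C^\infty$. We solve the Dirichlet problem with source $\chi e$ on a large ball.

For $m\ne0$ the equation is $L_mf=e$ with $e=O(\ep)$ in $C^\infty$. Choose a linear function $\lambda$ with $\lambda(m)=1$ and $|d\lambda|\le1$. Then $e^\lambda L_me^{-\lambda}=\pd_m-1+\ep P$, where $P$ has principal part $\sum g_{kl}\pd_k\pd_l$. Embed our neighborhood in a flat torus and extend $g$ to it as a positive definite matrix. G\aa rding's inequality gives, uniformly in $m$,
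\[
-\mathrm{Re}\,\big((\pd_m-1+\ep P)v,\,v\big)_{H^k}\ge(1-C_k\ep)\|v\|_{H^k}^2 ,
\]
and the same holds for the adjoint. So for small $\ep$ this elliptic operator is invertible, and its inverse stays bounded on each $H^k$ as $\ep\to0$. Applying the inverse to $\exp(\lambda)\chi e$ and multiplying by $\exp(-\lambda)$ gives $f=O(\ep)$ in $C^\infty$.

\emph{Step 3: the diagonal family.} Let $\delta=\delta(\ep)\to0$ so slowly that $\ep\le\delta^2$ and that the coefficients of $h^{\delta,\ep}-h^\delta$ of order at most $1/\delta$ are bounded by $\delta^2$ in $C^2(\overline U)$. The modes of order $j$ are sums of modes of $h^0$ of total order $j$, so they lie in a fixed finite set. The gauges $\nabla h^{\delta,\ep}$ are bounded and tend to $\nabla h^0$ in $L^1(U)$.

Since $\nabla^2h^\delta=O(\delta^{-1})$, we have $A-A^\delta=O(\delta)$ and $\ep A=O(\delta)$ uniformly. By \eqref{cayley}, $\Phi-A^\delta\to0$ in $L^1(U)$. The remaining claims follow from Lemma \ref{lem:current}.
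\end{proof}

\begin{remark}\label{rem:open}
Theorem \ref{thm:limits}(1) determines all limits of admissible families. Theorems \ref{thm:limits}(4) and \ref{thm:converse} determine, locally on the base, all limits of Tian--Todorov families with bounded gauges and finitely many chambers. We have not determined which Lipschitz solutions of \eqref{MA0} that are not piecewise affine are limits of exact Tian--Todorov solutions. Also, we prove exponential estimates only for exponents in a strictly convex cone. Otherwise a zero mode can be generated, and it obeys an elliptic equation without drift, to which Lemma \ref{lem:barrier} does not apply.
\end{remark}

\end{document}
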